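\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\orb}{\chi_{\mathrm{orb}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Graphs of functions and the two free entropies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Z$ be finite selfadjoint tuples in a tracial von Neumann algebra. We show that $\chi(X\cup Z)=-\infty$ whenever $W^*(X\cup Z)$ contains selfadjoint elements $x,z$ with $\delta_0(x,z)+\delta_0(x/X)+\delta_0(z/Z)<\delta_0(x)+\delta_0(z)$, where $\delta_0(\cdot/\cdot)$ is a relative free entropy dimension. This removes the hypothesis $x\in W^*(X)$ from a theorem of Jung. We then disprove the non-microstates analogue of Jung's theorem: if $X$ is a free semicircular $n$-tuple and $n\geq 2$, there is a semicircular $z\in W^*(X)$ for which $\chi^*(X\cup\{z\})$ is finite, and even arbitrarily close to its maximum. The analogue does hold when $z$ is a Lipschitz function of $X$, and this is sharp up to a power of a logarithm. The construction also shows that $-\infty<\chi<\chi^*$ occurs for two variables.
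\end{abstract}
\maketitle

\section*{introduction}

The graph of a measurable function is a Lebesgue null set. Jung \cite{jung} found a counterpart of this fact for Voiculescu's microstates free entropy $\chi$, which plays the role of a logarithmic volume. He proved that if $X$ is a selfadjoint tuple, $z$ is selfadjoint, and
\[ \delta_0(x,z)<\delta_0(x)+\delta_0(z)\quad\text{for some }x=x^*\in W^*(X), \]
then $\chi(X\cup\{z\})=-\infty$. In particular the entropy is $-\infty$ when $z\in W^*(X)$, that is, when $X\cup\{z\}$ is a graph over $X$. For the non-microstates entropy $\chi^*$ he obtained this conclusion only when $z$ is a polynomial in $X$.

The strongest version of Jung's theorem that we know of comes from the orbital free entropy $\orb$ of \cite{hmu,bd,ueda}. Ueda \cite{ueda} showed that $\chi(X\cup Z)\leq\chi(X)+\chi(Z)+\orb(X,Z)$, and that $\orb(X,Z)\leq\orb(Y,W)$ whenever $Y\subset W^*(X)$ and $W\subset W^*(Z)$. Our first result, Theorem \ref{micro}, drops the membership hypotheses from both Jung's and Ueda's theorems. If $x$ and $z$ are \emph{any} selfadjoint elements of $W^*(X\cup Z)$ with
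\[ \delta_0(x,z)+\delta_0(x/X)+\delta_0(z/Z)<\delta_0(x)+\delta_0(z), \]
then $\chi(X\cup Z)=-\infty$. Here $\delta_0(x/X)$ is the dimension of the set of microstates of $x$ lying over one microstate of $X$. It vanishes on $W^*(X)$ and, when that algebra is diffuse, on the algebra generated by its normalizer in $W^*(X\cup Z)$.

Since $\chi\leq\chi^*$ by \cite{bcg}, the improvement one would most like is to replace $\chi$ by $\chi^*$. We show that this is impossible, even for graphs. By Theorem \ref{graph}, for every free semicircular $n$-tuple $X$ with $n\geq2$, every $m\geq 1$ and every $\epsilon>0$, there is a free semicircular $m$-tuple $Z\subset W^*(X)$ with
\[ \chi^*(X\cup Z)>\tfrac{n+m}{2}\log(2\pi e)-\epsilon. \]
Up to $\epsilon$, this is the largest value that $\chi^*$ takes on $n+m$ variables of variance one. The restriction $n\geq2$ is necessary.

Some regularity is therefore needed in Jung's non-microstates theorem, and we find out nearly how much. Let $d_t(z)$ be the $L^2$-distance from $z$ to $W^*(X+\sqrt tS)$, where $S$ is free semicircular noise. Polynomials satisfy the Lipschitz condition $d_t(z)^2=O(t)$. We show that $d_t(z)^2=O(t|\log t|)$ forces $\chi^*(X\cup\{z\})=-\infty$, while for some constant $c$ the condition $d_t(z)^2=O(t|\log t|^c)$ does not. We do not determine the least such $c$.

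These examples bear on the unification problem. The first tuple with $-\infty<\chi<\chi^*$ was found recently by OpenAI \cite{openai}, and Jekel \cite{jekel} analyzed a variant. Both use many variables; the explicit counts are $2^{64}+1$ and about $5\cdot10^{15}$. Corollary \ref{pair} gives such an example with two variables, the smallest possible number. It also gives a pair in $L(\mathbb F_2)$ with $\delta_0<\delta^*$.

The main tool is Lemma \ref{fisher}, which produces conjugate variables for operator-valued semicircular families whose covariance is nearly scalar. Its closest relative is the cumulant estimate of \cite[Proposition 3.2]{openai}. That estimate concerns tuples with a free semicircular summand which is large compared with their higher cumulants. A graph has no such summand, and our proof is different. The superconvergence theorem of \cite{bv} is a one-variable antecedent.

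Section 1 fixes notation and Section 2 proves the microstates theorem. Section 3 contains two estimates on free Fisher information. Section 4 constructs the graphs of finite entropy, and Section 5 treats regularity.

\section{preliminaries and notation}

We work in a tracial von Neumann algebra $(M,\varphi)$, enlarged by free products when needed. Tuples are finite and selfadjoint. A \emph{semicircular family} is free, centered and of variance one. The letters $S,S_i$ denote a semicircular family free from the other data.

\vspace{.07in}

The microstate spaces $\Gamma(X;m,k,\gamma)$, the norm $|\cdot|_2$ and the volume are those of \cite{jung}, except that a matrix modelling $x_i$ is required to have norm at most $\|x_i\|+1$. Such cutoffs do not change the quantities below (\cite{bb}, \cite{junglemma}, \cite[Lemma 2.5]{ueda}). Let $K_\epsilon(A)$ be the least number of sets of diameter at most $\epsilon$ that cover $A$, let $\mathcal N_\epsilon(A)$ be the $\epsilon$-neighborhood of $A$, and let $m_k$ be Haar probability measure on the unitary group $U_k$. For an $n$-tuple $X$,
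\begin{align*}
\chi(X)&=\inf_{m,\gamma}\limsup_k\,[k^{-2}\log\vol\Gamma(X;m,k,\gamma)+n\log k],\\
\K_\epsilon(X)&=\inf_{m,\gamma}\limsup_k\, k^{-2}\log K_\epsilon(\Gamma(X;m,k,\gamma)),\qquad \delta_0(X)=\limsup_{\epsilon\to0}\frac{\K_\epsilon(X)}{|\log\epsilon|},\\
\orb(X,Z)&=\inf_{m,\gamma}\limsup_k\, k^{-2}\log\sup_{\xi,\zeta}m_k\{u:(\xi,u\zeta u^*)\in\Gamma(X\cup Z;m,k,\gamma)\}.
\end{align*}
The last formula is \cite[Proposition 2.4]{ueda}. We use three facts.

\begin{itemize}
\item[(M1)] If $Y\subset W^*(X)$, then for all $m,\gamma$ there are $m',\gamma'$ such that each element of $\Gamma(X;m',k,\gamma')$ extends to an element of $\Gamma(X\cup Y;m,k,\gamma)$. This follows from Kaplansky's theorem.
\item[(M2)] For a single selfadjoint $x$, the $\limsup$ defining $\chi(x)$ may be replaced by a $\liminf$. Moreover $\chi(x+\epsilon S)/|\log\epsilon|\to\delta_0(x)-1$ as $\epsilon\to0$, and $\delta_0(x)>0$ unless $x$ is a scalar \cite{v2,v3}.
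\item[(M3)] $\chi(X\cup Z)\leq\chi(X)+\chi(Z)+\orb(X,Z)$ \cite{ueda}.
\end{itemize}

\vspace{.07in}

Say that $\xi\in L^2(M)$ \emph{represents} a derivation $\delta$, defined on an algebra of formal polynomials and with values in the projective tensor product $M\hat\otimes M$, if $\varphi(\xi P)=(\varphi\otimes\varphi)(\delta P)$ for all $P$. For a subalgebra $B$ and $Y=Y^*$, let $\partial$ be the derivation with $\partial B=0$ and $\partial Y=1\otimes1$. The conjugate variable $J(Y:B)$ exists when some $\xi$ represents $\partial$, and it is the projection of any such $\xi$ onto $L^2(W^*(B,Y))$. In that case, for $a,b\in B$,
\begin{equation}\label{ab}
b\xi a\ \text{ represents the derivation that kills $B$ and sends $Y$ to }a\otimes b,
\end{equation}
as one sees by testing $\xi$ on $aPb$. By \cite[Section 3]{v5}, $J(Y:B)$ is unchanged if we replace $B$ by its weak closure, add a selfadjoint element of $B$ to $Y$, or adjoin to $B$ an algebra free from $W^*(B,Y)$. Also $J(S:B)=S$ if $S$ is free from $B$.

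The Fisher information $\Phi^*(Y_1,\dots,Y_n:B)$ is the sum of the $\|J(Y_i:B[Y_l:l\neq i])\|_2^2$, and $B$ is omitted when $B=\mathbb C$. The conjugate variables of $X+\sqrt tS$ are the projections of the $t^{-1/2}S_i$, so $\Phi^*(X+\sqrt tS)\leq n/t$. By definition
\[ \chi^*(X)=\frac n2\log(2\pi e)-\frac12\int_0^\infty\Big(\Phi^*(X+\sqrt tS)-\frac n{1+t}\Big)dt. \]
Hence $\chi^*(X)>-\infty$ if and only if $\Phi^*(X+\sqrt tS)$ is integrable near $t=0$. The entropy $\chi^*$ is additive over free tuples \cite{v5}.

\vspace{.07in}

Finally, $F$ denotes the distribution function of the semicircle law. Its inverse on $[0,1]$ is H\"older continuous with exponent $2/3$.

\section{vanishing free entropy}

For discrete random variables, mutual information and conditional entropy satisfy
\[ I(Y;W)\leq I(X;Z)+H(Y|X)+H(W|Z). \]
We prove a microstates version, in which $-\orb$ is the mutual information and covering numbers of fibers are the conditional entropies. The definitions are modelled on the relative entropies of \cite{shlrel,junghid} and on the $1$-bounded entropy of \cite{hayes}.

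Fix tuples $X,Z$ and put $N=W^*(X\cup Z)$. We assume that $N$ embeds in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor, since otherwise $\chi(X\cup Z)=\orb(X,Z)=-\infty$.

\begin{definition}
For a tuple $Y\subset N$, the fiber of $Y$ over $\xi$ is
\[ \Gamma(Y/\xi;m,k,\gamma)=\{\eta:(\xi,\zeta,\eta)\in\Gamma(X\cup Z\cup Y;m,k,\gamma)\text{ for some }\zeta\}. \]
Set
\begin{gather*}
\K_\epsilon(Y/X)=\inf_{m,\gamma}\limsup_k\,k^{-2}\log\sup_\xi K_\epsilon(\Gamma(Y/\xi;m,k,\gamma)),\\
h(Y/X)=\sup_{\epsilon>0}\K_\epsilon(Y/X),\qquad\delta_0(Y/X)=\limsup_{\epsilon\to0}\frac{\K_\epsilon(Y/X)}{|\log\epsilon|}.
\end{gather*}
Let $\Pi(X)$ be the set of $a\in N$ with $h(\{\operatorname{Re}a,\operatorname{Im}a\}/X)=0$. The quantities relative to $Z$ are defined symmetrically.
\end{definition}

The set $\Pi(X)$ is a relative form of the Pinsker algebras of \cite{hjns}. The next proof adapts standard arguments from \cite{gs,hayes}.

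\begin{lemma}\label{pinsker}
$\Pi(X)$ is a von Neumann algebra containing $X$. It contains every unitary $u\in N$ for which $u\Pi(X)u^*\cap\Pi(X)$ is diffuse.
\end{lemma}

\begin{proof}
Clearly $X\subset\Pi(X)$, and $\K_{2\epsilon}(Y\cup Y'/X)\leq\K_\epsilon(Y/X)+\K_\epsilon(Y'/X)$. Let $a=a^*\in W^*(\Pi(X))$ and $\epsilon>0$. Choose a tuple $Y\subset\Pi(X)$ and a polynomial $f$ with $\|a-f(Y)\|_2<\epsilon/3$. By (M1), sufficiently accurate fibers of $a$ lie within $\epsilon/3$ of the images under $f$ of the fibers of $Y$. Since $f$ is Lipschitz on norm-bounded sets, $\K_\epsilon(a/X)\leq h(Y/X)=0$. This proves the first assertion.

For the second, take $a,b\in\Pi(X)$, uniformly distributed on $[0,1]$, with $uau^*=b$. Let $y_k$ be the diagonal matrix with entries $1/k,2/k,\dots,1$, and let $0<\epsilon<1$. For accurate enough microstates and large $k$, each fiber of $\{a,b\}$ lies within $\epsilon^2/4$ of a set of at most $e^{\epsilon k^2}$ pairs $(v_1y_kv_1^*,v_2y_kv_2^*)$ with $v_1,v_2\in U_k$. By (M1), each point of a sufficiently accurate fiber of $u$ is then within $\epsilon$ of some $v_2vv_1^*$, where $v\in U_k$ and $|vy_k-y_kv|_2<\epsilon^2$. Such a $v$ is within $\epsilon$ of the $|\cdot|_2$-unit ball of the matrices supported on the band $|i-j|\leq\epsilon k$. These matrices form a real space of dimension at most $5\epsilon k^2$. Thus $\K_{6\epsilon}(u/X)\leq\epsilon+5\epsilon\log(3/\epsilon)$. The right side tends to $0$ with $\epsilon$ while the left side increases, so $h(u/X)=0$.
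\end{proof}

\begin{lemma}\label{pigeon}
Let $Y,W\subset N$ be tuples and fix $\epsilon,m,\gamma$. Let $\pi_k$ be the supremum of
\[ m_k\{u:(\eta,u\theta u^*)\in\mathcal N_{2\epsilon}(\Gamma(Y\cup W;m,k,\gamma))\} \]
over $\eta\in\Gamma(Y;m,k,\gamma)$ and $\theta\in\Gamma(W;m,k,\gamma)$. Then
\[ \orb(X,Z)\leq\limsup_k k^{-2}\log\pi_k+\K_\epsilon(Y/X)+\K_\epsilon(W/Z). \]
\end{lemma}

\begin{proof}
Let $m_1\geq m$ and $\gamma_1\leq\gamma$. By (M1) there are $m_2,\gamma_2$ such that every element of $\Gamma(X\cup Z;m_2,k,\gamma_2)$ extends to $\Gamma(X\cup Z\cup Y\cup W;m_1,k,\gamma_1)$. Fix $\xi$ and $\zeta$. Take minimal covers of $\Gamma(Y/\xi;m_1,k,\gamma_1)$ and $\Gamma(W/\zeta;m_1,k,\gamma_1)$ by subsets of diameter at most $\epsilon$, and mark one point in each subset.

Suppose $(\xi,u\zeta u^*)\in\Gamma(X\cup Z;m_2,k,\gamma_2)$, and extend it by $(\eta',\theta')$. Then $\eta'$ lies in the fiber over $\xi$. By unitary invariance, $u^*\theta'u$ lies in the fiber over $\zeta$. So for some marked points $\eta,\theta$, the pair $(\eta,u\theta u^*)$ is within $2\epsilon$ of $(\eta',\theta')\in\Gamma(Y\cup W;m,k,\gamma)$. The set of such $u$ therefore has measure at most $\pi_k$ times the product of the two covering numbers. Take the supremum over $\xi,\zeta$, the limit in $k$, and the infimum over $m_1,\gamma_1$.
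\end{proof}

\begin{theorem}\label{micro}
Let $X,Z$ and $N$ be as above.
\begin{enumerate}
\item If $Y,W\subset N$ are tuples with $h(Y/X),h(W/Z)<\infty$, then
\[ \orb(X,Z)\leq\orb(Y,W)+h(Y/X)+h(W/Z). \]
\item If $x,z\in N$ are selfadjoint and
\[ \delta_0(x,z)+\delta_0(x/X)+\delta_0(z/Z)<\delta_0(x)+\delta_0(z), \]
then $\orb(X,Z)=-\infty$ and $\chi(X\cup Z)=-\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Given $m,\gamma$, choose $\epsilon$ so small that every point of $\mathcal N_{2\epsilon}(\Gamma(Y\cup W;m,k,\gamma))$ obeying the norm cutoffs lies in $\Gamma(Y\cup W;m,k,2\gamma)$. Apply Lemma \ref{pigeon} and take the infimum over $m,\gamma$.

(2) Fix $\epsilon$, and put $A=\Gamma(x+\epsilon S;m,k,\gamma)$ and $B=\Gamma(z+\epsilon S;m,k,\gamma)$. The distance between the unitary orbits of two selfadjoint matrices is the quadratic Wasserstein distance between their spectral distributions. For $x$ and $x+\epsilon S$ this distance is at most $\epsilon$. So if $m$ is large and $\gamma$ is small, then for all $\eta\in\Gamma(x;m,k,\gamma)$, $\theta\in\Gamma(z;m,k,\gamma)$, $a\in A$ and $b\in B$, there are unitaries $v,w$ with $|a-v\eta v^*|_2<2\epsilon$ and $|b-w\theta w^*|_2<2\epsilon$.

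Write $\Gamma=\Gamma(x,z;m,k,\gamma)$. If $(\eta,u\theta u^*)\in\mathcal N_{2\epsilon}(\Gamma)$ and $u'=vuw^*$, then $(a,u'bu'^*)\in\mathcal N_{6\epsilon}(\Gamma)$. Conjugation preserves volume, so Fubini's theorem gives
\[ \vol\mathcal N_{6\epsilon}(\Gamma)\geq\int_{A\times B}m_k\{u':(a,u'bu'^*)\in\mathcal N_{6\epsilon}(\Gamma)\}\,da\,db\geq\pi_k\vol(A)\vol(B). \]
The left side is at most $K_\epsilon(\Gamma)$ times the volume of a ball of radius $7\epsilon$ in $\mathbb R^{2k^2}$. By Lemma \ref{pigeon}, (M2) and Stirling's formula,
\begin{multline*}
\orb(X,Z)+\chi(x+\epsilon S)+\chi(z+\epsilon S)\\
\leq\K_\epsilon(x,z)+\K_\epsilon(x/X)+\K_\epsilon(z/Z)+2\log(7\epsilon)+\log(\pi e).
\end{multline*}
If $\orb(X,Z)$ were finite, we could divide by $|\log\epsilon|$ and let $\epsilon\to0$. By (M2) this would contradict the hypothesis. So $\orb(X,Z)=-\infty$, and (M3) finishes the proof.
\end{proof}

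\begin{corollary}
If $\chi(X\cup Z)>-\infty$, then $\delta_0(x,z)=\delta_0(x)+\delta_0(z)$ for all selfadjoint $x\in\Pi(X)$ and $z\in\Pi(Z)$. In particular, the von Neumann algebras generated by the normalizers of $W^*(X)$ and of $W^*(Z)$ in $N$ intersect in the scalars.
\end{corollary}

\begin{proof}
The first claim follows from the theorem and the subadditivity of $\delta_0$. Taking $x=z$ shows that $\Pi(X)\cap\Pi(Z)=\mathbb C$. Finite entropy makes $W^*(X)$ and $W^*(Z)$ diffuse, so Lemma \ref{pinsker} applies to their normalizers.
\end{proof}

Jung's theorem is the case $x\in W^*(X)$, $Z=\{z\}$. The algebra $\Pi(X)$ can be larger than $W^*(X)$ even when the entropy is finite. For example, let $X=\{s\}$ be semicircular, let $w$ be a symmetry of trace zero tensor independent of $s$, and let $Z=\{w+S\}$. Compressing $w+S$ to the diagonal blocks of finer and finer spectral partitions of $s$ recovers $w$. Hence $w\in N$, and $w\in\Pi(X)\setminus W^*(X)$.

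\section{free Fisher information estimates}

Let $\Omega$ be a probability space and let $\cA=\bigoplus_{a=1}^kL^\infty(\Omega)p_a$ be a unital subalgebra of $M$, with $\varphi(gp_a)=k^{-1}\int g$. From now on $k$ counts these blocks. Let $D$ be the span of the $p_a$, and let $E$ be the conditional expectation onto $\cA$. Let $Y_1,\dots,Y_d$ be selfadjoint elements whose $\cA$-valued free cumulants of order at least three vanish. Up to their means they form an $\cA$-valued semicircular system \cite{shlA}. Write $\eta_{ij}(g)=E((Y_i-EY_i)g(Y_j-EY_j))$, and define functions $f_{ia}$ and operators $K_{ij}^{ab}$ on $L^\infty(\Omega)$ by
\[ p_aE(Y_i)=f_{ia}p_a,\qquad p_a\eta_{ij}(gp_b)=k^{-1}\Big(\delta_{ij}\int g+K_{ij}^{ab}g\Big)p_a. \]
These all vanish exactly when the $Y_i$ form a semicircular family free from $\cA$.

We measure their size in a unital $*$-subalgebra $\cW\subset L^\infty(\Omega)$ with a submultiplicative norm satisfying $\|1\|_\cW=1$ and $\|g\|_\infty\leq\|g\|_\cW=\|\bar g\|_\cW$.

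\begin{lemma}\label{fisher}
Suppose that $\epsilon\leq1/18$ and
\[ 2\sqrt k\,\max_a\sum_i\|f_{ia}\|_\cW\leq\epsilon,\qquad4\sum_{i,j,a,b}\|K_{ij}^{ab}\|_{\cW\to\cW}\leq\epsilon. \]
Then each $\xi_i=J(Y_i:D[Y_l:l\neq i])$ exists, and $\|\xi_i\|_2^2\leq(1-\epsilon)^{-1}$.
\end{lemma}

\begin{proof}
Part 1: We first solve the moment recursion in a normed algebra of formal series. An \emph{edge} is a triple $e=(a,i,b)$, which stands for $p_aY_ip_b$. A \emph{path} $w$ is a string of $|w|$ consecutive edges, and the paths of length zero are the $p_a$. Write $w(Y)$ for the corresponding product. We use formal series in the paths with coefficients in $\cW$. They are multiplied by concatenation, with unit $\sum p_a$, and the operators $\int$ and $K_{ij}^{ab}$ act on their coefficients.

Since $\cA$ is abelian, $E(w(Y))=0$ unless $w$ is a loop. For a loop at $a$ write $E(w(Y))=g(w)p_a$, and set $\mathbf g=\sum g(w)w$. In the moment-cumulant formula the first letter of $w$ is either a singleton or is paired with a later letter. Hence $\mathbf g=1+H\mathbf g$, where
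\[ H=\sum_{a,i}f_{ia}\,(a,i,a)+k^{-1}\sum_{a,b,i,j}(a,i,b)\Big[\delta_{ij}\int\mathbf g+K_{ij}^{ab}\mathbf g\Big](b,j,a). \]
This also shows by induction that $g(w)\in\cW$.

The scalar series $\mathbf m=\int\mathbf g$ is supported on loops and has constant term $1$, so it is invertible. Put $u_e=\mathbf me$, $u_{e_1\cdots e_r}=u_{e_1}\cdots u_{e_r}$ and $u_{p_a}=p_a$. This is the substitution that underlies the $R$-transform and the free Appell polynomials \cite{ansh}. Each $u_w$ equals $w$ plus longer paths with the same endpoints. So every series has a unique expansion $\sum c(w)u_w$. With $\lambda=2\sqrt k$, define the submultiplicative seminorms
\[ \Big\|\sum_wc(w)u_w\Big\|_{(n)}=\max_a\sum_{w\text{ starts at }a,\ |w|\leq n}\lambda^{|w|}\|c(w)\|_\cW. \]

Let $\Psi=\mathbf g\mathbf m^{-1}=\sum\psi(w)u_w$. This series is supported on loops, $\int\Psi=1$, and $\mathbf ge=\Psi u_e$. The recursion gives $(\mathbf m-\mathbf mH)\Psi=1$, and $\mathbf mH$ differs by a scalar series from
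\[ V=\sum_{a,i}f_{ia}u_{(a,i,a)}+k^{-1}\sum_{a,b,i,j}u_{(a,i,b)}\,(K_{ij}^{ab}\Psi)\,u_{(b,j,a)}. \]
So $(L-V)\Psi=1$ for a scalar series $L$. Integrating shows that $L=1+\int V\Psi$, and thus
\[ \Psi=1+V\Psi-\Big(\int V\Psi\Big)\Psi. \]
We have $\|\Psi\|_{(0)}=1$. If $\|\Psi\|_{(n-1)}\leq2$, the hypotheses give $\|V\|_{(n)}\leq3\epsilon$. Since $V$ has no constant term, it follows that $\|\Psi\|_{(n)}\leq1+6\epsilon+12\epsilon\leq2$. Therefore
\begin{equation}\label{psi}
\sum_{w\text{ a loop at }a}\lambda^{|w|}\|\psi(w)\|_\cW\leq2\qquad(1\leq a\leq k).
\end{equation}

\vspace{.07in}

\noindent Part 2: Let $P$ be a finite complex linear combination of paths, and write $\|P\|_2=\|P(Y)\|_2$. A series $\mathbf c=\sum c(w)w$ acts on paths by $w\cdot\mathbf c=\sum_{w=w'w''}c(w')\otimes w''$. For scalar series this is a right action. Put
\[ \Delta_eP=P\cdot(\mathbf ge),\qquad D_eP=P\cdot u_e=\int\Delta_eP,\qquad\nu(P)^2=k^{-1}\sum_e\|D_eP\|_2^2. \]
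We claim that
\begin{equation}\label{nu}
(1-\epsilon)\,\nu(P)^2\leq\|P\|_2^2.
\end{equation}
This is trivial in degree zero. Suppose it holds in all degrees below that of $P$. Then $\|D_eQ\|_2\leq\lambda\|Q\|_2$ for $Q$ of lower degree. Each $D_e$ lowers the degree, and $\|D_eP\|_2\leq\sqrt k\,\nu(P)$ by definition. Hence $\|P\cdot u_{we}\|_2\leq\lambda^{|w|}\sqrt k\,\nu(P)$. By (\ref{psi}) and the identity $\mathbf ge=\Psi u_e$,
\begin{equation}\label{proj}
\Delta_eP=\sum_w\psi(w)\otimes(P\cdot u_{we}),\qquad\sum_w\|\psi(w)\|_\cW\,\|P\cdot u_{we}\|_2\leq2\sqrt k\,\nu(P).
\end{equation}

Now expand $\varphi(P(Y)^*P(Y))$ by the $\cA$-valued moment-cumulant formula. The partitions with no pair joining $P^*$ to $P$ contribute $\|E(P(Y))\|_2^2\geq0$. Sort the others by the innermost such pair. Inside that pair the two sides are partitioned separately, and outside it the partition is unrestricted. This gives
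\[ \|P\|_2^2\geq\sum_{a,b,i,j}\ \sum\varphi\big(Q(Y)^*\,p_b\,\eta_{ij}(\bar gg'p_a)\,Q'(Y)\big), \]
where the inner sum runs over the terms of $\Delta_{(a,i,b)}P=\sum g\otimes Q$ and $\Delta_{(a,j,b)}P=\sum g'\otimes Q'$.

The term $k^{-1}\delta_{ij}\int$ of the covariance contributes $k^{-1}\sum_e\|\Delta_eP\|^2$, with norms taken in $L^2(\Omega)\otimes L^2(M)$. This is at least $\nu(P)^2$. By (\ref{proj}), the remaining terms contribute at most
\[ k^{-1}\sum_{a,b,i,j}\|K_{ij}^{ba}\|\cdot4k\,\nu(P)^2\leq\epsilon\,\nu(P)^2 \]
in absolute value. This proves (\ref{nu}).

\vspace{.07in}

\noindent Part 3: Let $\partial_i$ be the derivation that sends $Y_i$ to $1\otimes1$ and kills $D$ and the other $Y_l$. Then $(\varphi\otimes\varphi)(\partial_iP)=k^{-1}\sum_{a,b}\varphi(D_{(a,i,b)}P)$. Since $D_{(a,i,b)}P=p_bD_{(a,i,b)}P$, the Cauchy--Schwarz inequality gives
\[ |(\varphi\otimes\varphi)(\partial_iP)|\leq k^{-3/2}\sum_{a,b}\|D_{(a,i,b)}P\|_2\leq\nu(P)\leq(1-\epsilon)^{-1/2}\|P\|_2. \]
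The Riesz representation theorem now provides $\xi_i$.
\end{proof}

In our applications Lemma \ref{fisher} controls every conjugate variable but one. The next lemma recovers the last one from the others.

\begin{lemma}\label{last}
Let $x$ be a standard semicircular element and let $z_1,\dots,z_m$ be selfadjoint. Let $\xi_0,\dots,\xi_m$ be the conjugate variables of $W_0=x+\sqrt tS_0$, $W_i=z_i+\sqrt tS_i$. Then
\[ \|\xi_0\|_2^2\leq\frac1{1+t}+2\Big(\frac\Lambda t\Big)^{2/3},\qquad\text{where }\Lambda=\Big\|\sum_{i=1}^m[\xi_i,W_i]\Big\|_2. \]
\end{lemma}

\begin{proof}
We use Voiculescu's identity $\sum_{i=0}^m[\xi_i,W_i]=0$ \cite{v6}. It holds because pairing the left side with a monomial gives a telescoping sum.

Let $E_W$ be the expectation onto $W^*(W_0,\dots,W_m)$. The element $S'=S_0-\sqrt t(1+t)^{-1}W_0$ lies in the span of $x$ and $S_0$ and is orthogonal to $W_0$. So it is free from $W_0$, and $\|S'\|_2\leq1$. We have an orthogonal decomposition $\xi_0=(1+t)^{-1}W_0+\zeta$ with $\zeta=t^{-1/2}E_W(S')$, and the identity above gives $\|[W_0,\zeta]\|_2=\Lambda$.

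Let $Q$ be the spectral projection for $[-\delta,\delta]$ of the selfadjoint operator $[W_0,\cdot\,]$ on $L^2(M)$. It commutes with $E_W$. By freeness, the spectral measure of $[W_0,\cdot\,]$ at $S'$ is $\|S'\|_2^2$ times the law of the difference of two classically independent copies of $W_0$. That law has density at most $1/\pi$. So $\|Q\zeta\|_2^2\leq\delta/t$, while $\|(1-Q)\zeta\|_2^2\leq\Lambda^2/\delta^2$. Take $\delta=(t\Lambda^2)^{1/3}$, or let $\delta\to0$ if $\Lambda=0$.
\end{proof}

\section{graphs with finite non-microstates entropy}

Think of $x$ as a diagonal matrix and of $y$ as a Gaussian matrix. Let $z$ be the Schur product of $y$ with a rough function of the eigenvalues of $x$. Then $z$ is determined by $x$ and $y$. Noise added to $x$, however, hides the finest oscillations of the multiplier, and the part of $z$ that comes from them should look like a new semicircular variable. We arrange for the variance of this part to decay very slowly as the noise tends to zero.

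Let $x,y$ be a semicircular family. The binary digits of $F(x)$ identify $W^*(x)$ with $L^\infty(G)$, where $G=(\mathbb Z/2)^{\mathbb N}$. The characters $\alpha$ of $G$ form an orthonormal group of symmetries free from $y$, so the elements $\alpha y\alpha$ form a semicircular family. For real $T\in L^2(G)$ put
\[ y(T)=\sum_\alpha\widehat T(\alpha)\,\alpha y\alpha\in W^*(x,y). \]
The series converges in norm, $\|y(T)\|=2\|T\|_2$, and $y(1)=y$. Orthonormal functions give semicircular families. The $y(T)$ also form a $W^*(x)$-valued semicircular system, of the band matrix type studied in \cite{shlband}. Since
\[ E_{W^*(x)}(y(T)\,\alpha\,y(T'))=\widehat{TT'}(\alpha)\,\alpha, \]
the covariance of $y(T)$ and $y(T')$ is convolution by $TT'$.

Given $n$, put $k=2^n$ and write $G=(\mathbb Z/2)^n\times\Omega$. For $a\in(\mathbb Z/2)^n$ let $p_a$ be the indicator of $\{a\}\times\Omega$. If $L$ depends only on the first $n$ digits, then $y(LT)=\sum_{a,b}L(a+b)\,p_ay(T)p_b$, as one checks on characters.

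\begin{lemma}\label{schur}
There is an absolute constant $C_0$ with the following property. Let $T_1,\dots,T_m$ be bounded real functions on $G$, and let $\rho,\kappa>0$. Suppose that for every $a\in(\mathbb Z/2)^n$,
\begin{enumerate}
\item the matrix $C(a)=\big(\int_\Omega(T_iT_l)(a,\cdot)\big)_{i,l}$ is at least $\rho I$, and
\item the Fourier coefficients of each $(T_iT_l)(a,\cdot)$ at nontrivial characters of $\Omega$ have modulus at most $\kappa$.
\end{enumerate}
If $\epsilon=\max\{C_0k^{-1/6}t^{-1/2},\,4m^3k^2\kappa/\rho\}$ is at most $1/18$, then
\[ \Phi^*\big(y(T_1),\dots,y(T_m):W^*(x+\sqrt tS_0)\big)\leq\frac m{\rho(1-\epsilon)}. \]
\end{lemma}

\begin{proof}
Put $R_i(a,\cdot)=\sum_l(C(a)^{-1/2})_{il}T_l(a,\cdot)$. Let $x_r$ be the conditional expectation of $x$ given the first $r$ digits. We apply Lemma \ref{fisher} to $\cA=W^*(x)$ and
\[ Y_0=t^{-1/2}(x-x_n)+S_0,\qquad Y_i=y(R_i)\quad(1\leq i\leq m). \]
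For $\cW$ we take the Wiener algebra of $\Omega$, with norm $\sum_\alpha|\widehat g(\alpha)|$.

Only $Y_0$ has a nonzero mean. H\"older continuity of $F^{-1}$ gives $\|x_{r+1}-x_r\|\leq C2^{-2r/3}$. For $r\geq n$, the restriction of $x_{r+1}-x_r$ to $\{a\}\times\Omega$ has at most $2^{r-n}$ nonzero Fourier coefficients. By Cauchy--Schwarz,
\[ \|f_{0a}\|_\cW\leq Ct^{-1/2}\sum_{r\geq n}2^{(r-n)/2}2^{-2r/3}=\tfrac12C_0t^{-1/2}k^{-2/3}, \]
where the equality defines $C_0$.

We have $K_{il}^{ab}=0$ if $i=0$ or $l=0$. Otherwise $K_{il}^{ab}$ is convolution by $(R_iR_l)(a+b,\cdot)-\delta_{il}$. This function has mean zero and Fourier coefficients bounded by $m\kappa/\rho$, so $\|K_{il}^{ab}\|\leq m\kappa/\rho$. Thus Lemma \ref{fisher} applies, and it gives $\xi_1,\dots,\xi_m$. Put
\[ \xi_i'=\sum_{a,b,l}(C(a+b)^{-1/2})_{il}\,p_b\xi_lp_a. \]
By (\ref{ab}), $\xi_i'$ represents a derivation that sends $y(T_l)$ to $\delta_{il}1\otimes1$ and kills $x+\sqrt tS_0=x_n+\sqrt tY_0$. The spaces $p_bL^2(M)p_a$ are mutually orthogonal, so $\sum\|\xi_i'\|_2^2\leq\rho^{-1}\sum\|\xi_l\|_2^2$.
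\end{proof}

We next make hypothesis (2) automatic. Fix a large integer $n_0$, and put $n_{j+1}=7n_j+1$ and $k_j=2^{n_j}$. For $j\geq0$, name the $6n_j+1$ digits in positions $n_j+1,\dots,n_{j+1}$ as $\omega_0,\omega_1,\omega_1',\dots,\omega_{3n_j},\omega_{3n_j}'$, and set
\[ b_{j+1}=(-1)^{\omega_0+\sum_{r=1}^{3n_j}\omega_r\omega_r'}. \]
The functions $b_1,b_2,\dots$ are independent uniform signs. The four Fourier coefficients of $(-1)^{\omega\omega'}$ are $\pm1/2$, so those of $b_{j+1}$ have modulus at most $k_j^{-3}$. Products of the $b_i$ over distinct finite index sets have disjoint Fourier supports. If $T$ is a bounded Borel function of $b_1,b_2,\dots$ and $a\in(\mathbb Z/2)^{n_j}$, we may expand $T(a,\cdot)$ in products of $b_{j+1},b_{j+2},\dots$. This gives
\begin{equation}\label{flat}
\big|\widehat{T(a,\cdot)}(\alpha)\big|\leq k_j^{-3}\|T\|_\infty\qquad(\alpha\neq1).
\end{equation}

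\begin{lemma}\label{finite}
Let $\tau_1,\dots,\tau_m$ be bounded real Borel functions on $\{\pm1\}^{\mathbb N}$. Suppose there is $c>0$ such that, for each $j\geq0$, the conditional expectation of the matrix $(\tau_i\tau_l)_{i,l}$ given the first $j$ signs is at least $c2^{-j}I$. Put $T_i=\tau_i(b_1,b_2,\dots)$. Then for all large $n_0$,
\[ \chi^*(x,y(T_1),\dots,y(T_m))>-\infty. \]
If the $\tau_i$ are orthonormal, this entropy tends to $\frac{m+1}2\log(2\pi e)$ as $n_0\to\infty$.
\end{lemma}

\begin{proof}
Use the notation of Lemma \ref{last} with $z_i=y(T_i)$, and let $W=(W_0,\dots,W_m)$. Let $\xi_i^0$ be the conjugate variables of $z_1,\dots,z_m$ relative to $W^*(W_0)$. When they exist, the facts in Section 1 give
\begin{equation}\label{two}
\xi_i=E_W(\xi_i^0)=t^{-1/2}E_W(S_i)\qquad(1\leq i\leq m).
\end{equation}

By (\ref{flat}), conditions (1) and (2) of Lemma \ref{schur} hold for $n=n_j$, with $\rho=c2^{-j}$ and $\kappa=k_j^{-3}\max_i\|\tau_i\|_\infty^2$. If $n_0$ is large, then $4m^3k_j^2\kappa/\rho\leq1/18$ for every $j$. Given $t\in(0,1]$, take the least $j$ with $C_0k_j^{-1/6}t^{-1/2}\leq1/18$. Since $n_j\geq7^j$, minimality gives $2^j\leq C\log(2/t)$. Here and below $C$ is independent of $t$ and $n_0$. Lemma \ref{schur} and (\ref{two}) now yield $\sum_{i\geq1}\|\xi_i\|_2^2\leq C\log(2/t)$. By Lemma \ref{last},
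\begin{equation}\label{dom}
\Phi^*(W)\leq Ct^{-2/3}\log(2/t)\qquad(0<t\leq1).
\end{equation}
This is integrable, which proves the first assertion.

Suppose the $\tau_i$ are orthonormal. Fix $t>0$ and let $n_0\to\infty$. Lemma \ref{schur} applies with $n=n_0$, $\rho=1$ and $\epsilon\to0$. Since $\varphi(\xi_i^0z_i)=1=\|z_i\|_2$, we get
\[ \sum_i\|\xi_i^0-z_i\|_2^2=\sum_i\|\xi_i^0\|_2^2-m\to0. \]
By (\ref{two}), $(1+t)\xi_i-W_i=E_W(\xi_i^0-z_i)\to0$ for $i\geq1$. So $\|\xi_i\|_2^2\to(1+t)^{-1}$ and $\Lambda\to0$. Lemma \ref{last} then gives $\Phi^*(W)\to(m+1)/(1+t)$. The nonnegative function $\Phi^*(W)-(m+1)/(1+t)$ is dominated by (\ref{dom}) on $(0,1]$ and by $(m+1)/t^2$ on $[1,\infty)$. The second assertion follows by dominated convergence.
\end{proof}

\begin{theorem}\label{graph}
Let $n\geq2$, $m\geq1$ and $\epsilon>0$, and let $X$ be a semicircular family of $n$ elements. There is a semicircular family $Z\subset W^*(X)$ of $m$ elements such that
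\[ \chi^*(X\cup Z)>\frac{n+m}2\log(2\pi e)-\epsilon. \]
\end{theorem}

\begin{proof}
By additivity of $\chi^*$ over free tuples we may assume that $X=\{x,y\}$. Put
\[ T_0=1,\qquad T_l=\sum_{r\geq1}2^{-r/2}\,b_{(r-1)m+l}\quad(1\leq l\leq m). \]
These functions are orthonormal and bounded by $3$. Given $b_1,\dots,b_j$, the functions $T_1,\dots,T_m$ are independent, with means $L_l\in[-3,3]$ and variances at least $2^{-j}$. For real $c_0,\dots,c_m$, the conditional second moment of $\sum c_lT_l$ is therefore at least
\[ \Big(c_0+\sum_{l\geq1}c_lL_l\Big)^2+2^{-j}\sum_{l\geq1}c_l^2\geq\frac{2^{-j}}{18m+1}\sum_{l\geq0}c_l^2. \]
So Lemma \ref{finite} applies to $T_0,\dots,T_m$. Since $y(T_0)=y$, we can take $Z=\{y(T_1),\dots,y(T_m)\}$ with $n_0$ large.
\end{proof}

There is no such example for $n=1$. In that case $X$ and $Z$ commute, whereas a tuple with finite $\chi^*$ satisfies no polynomial relation \cite{msw}.

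A different multiplier separates the two entropies of a pair. Recall that they agree for one variable \cite{v5}, and that $\delta^*$ denotes the non-microstates free entropy dimension.

\begin{corollary}\label{pair}
For every $\epsilon\in(0,1)$ there is a selfadjoint pair $Y$ in $L(\mathbb F_2)$ with
\[ \chi(Y)=-\infty<\chi^*(Y),\qquad\delta_0(Y)\leq1+\epsilon,\qquad\delta^*(Y)=2. \]
For every $K>0$ there is a selfadjoint pair $Y'$ with $-\infty<\chi(Y')<\chi^*(Y')-K$.
\end{corollary}

\begin{proof}
Choose $r$ with $2^{1-r}<\epsilon$, and let
\[ O=\bigcup_{j\geq0}\{b_{j+1}=b_{j+2}=\dots=b_{2j+r}=1\}\subset G. \]
This set has measure less than $\epsilon$. Its conditional measure given $b_1,\dots,b_j$ is at least $2^{-j-r}$. Put $z=y(1_O)$ and $Y=\{x,z\}$. By Lemma \ref{finite}, $\chi^*(Y)>-\infty$ for large $n_0$. Then $\delta^*(Y)=2$ by \cite[Corollary 3.2]{jung}.

Given $\delta>0$, choose $O'\subset O$, depending on finitely many digits, such that $O\setminus O'$ has measure less than $\delta^2$. Then $\|z-\sum_{a+b\in O'}p_azp_b\|_2<\delta$. The $p_a$ are spectral projections of $x$ for intervals, and $x$ has no atoms. So the same inequality holds for sufficiently accurate microstates. Each fiber of $z$ over a microstate of $x$ is thus within $\delta$ of a bounded ball in a subspace whose dimension is at most $\epsilon$ times that of the ambient space. Hence $\delta_0(z/\{x\})\leq\epsilon$. By the relative microstates formula of \cite{junghid}, $\delta_0(x,z)$ is $\delta_0(x)$ plus the covering dimension of the fibers over a fixed sequence of microstates of $x$. So $\delta_0(Y)\leq1+\epsilon<2$, and $\chi(Y)=-\infty$ by Theorem \ref{micro}.

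Finally let $Y'=Y+\sqrt tS$. Then $\chi^*(Y')\geq\chi^*(Y)$ by \cite[Lemma 3.1]{jung}. Since $Y$ has microstates, translating the microstates of $\sqrt tS$ and using asymptotic freeness \cite{vfree} shows that $\chi(Y')>-\infty$. By upper semicontinuity \cite{v2}, $\chi(Y')\to-\infty$ as $t\to0$.
\end{proof}

\section{almost Lipschitz graphs}

For a tuple $X$ and $a\in W^*(X)$, put $d_t(a)=\|a-E_{W^*(X+\sqrt tS)}(a)\|_2$. This is a seminorm, and
\begin{equation}\label{leib}
d_t(x_i)\leq\sqrt t,\qquad d_t(ab)\leq\|a\|d_t(b)+\|b\|d_t(a),\qquad d_t(f(a))\leq\operatorname{Lip}(f)\,d_t(a),
\end{equation}
the last for selfadjoint $a$. Thus $d_t(z)^2=O(t)$ whenever $z$ is built from $X$ by algebraic operations and Lipschitz functional calculus. The following Cram\'er--Rao argument extends the entropy statement of \cite[Lemma 3.3]{jung} to all such $z$.

\begin{lemma}\label{dini}
Let $z=z^*\in W^*(X)$. If $\int_0^1(t+d_t(z)^2)^{-1}dt=\infty$, and in particular if $d_t(z)^2=O(t|\log t|)$ as $t\to0$, then $\chi^*(X\cup\{z\})=-\infty$.
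\end{lemma}

\begin{proof}
Let $B=W^*(X+\sqrt tS)$ and $\xi=J(z+\sqrt tS_0:B)$. Then $\varphi(\xi(z+\sqrt tS_0-E_Bz))=1$. Hence $\|\xi\|_2^2\geq(t+d_t(z)^2)^{-1}$.
\end{proof}

\begin{theorem}\label{sharp}
There are a $4$-tuple $X$, a selfadjoint $z\in W^*(X)$ and a constant $c$ such that $d_t(z)^2=O(t|\log t|^c)$ as $t\to0$, and $\chi^*(X\cup\{z\})>-\infty$.
\end{theorem}

\begin{proof}
We write $k^{O(1)}$ for a quantity bounded by $k^C$, where $C$ is an absolute constant.

\vspace{.07in}

\noindent Part 1: We construct $X$ and $z$. Let $x,s,y,v$ be a semicircular family. For $j\geq1$ put $k_j=200j^9$ and $\theta_j=2/k_j$. Choose mutually orthogonal spectral projections $q_j$ of $x$, corresponding to intervals, with $\varphi(q_j)=\theta_j$. Set
\[ u=s-\sum_j(1-2^{-j})q_jsq_j,\qquad X=\{x,u,y,v\}. \]
The elements $s_j=\theta_j^{-1/2}q_jsq_j=2^j\theta_j^{-1/2}q_juq_j$ and $y_j=\theta_j^{-1/2}q_jyq_j$ lie in $W^*(X)$. They form a semicircular family in $q_jMq_j$ with its normalized trace. If $f=e^{2\pi iF}$, then $h_j=q_jf(s_j)$ is a Haar unitary of this corner, and it generates the same algebra as $s_j$.

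Fix $j$, and write $k=k_j$ and $q=q_j$. By the greedy algorithm we can choose disjoint sets of integers $\Lambda_0=\{0\},\Lambda_1,\dots,\Lambda_{k^2}$ with the following properties: $|\Lambda_\alpha|=k^{24}$ for $\alpha\geq1$, all elements have size $k^{O(1)}$, and each nonzero integer is a difference of two elements of $\bigcup\Lambda_\alpha$ in at most one way. Put
\[ w_\alpha=|\Lambda_\alpha|^{-1/2}\sum_{n\in\Lambda_\alpha}h_j^ny_jh_j^{-n},\qquad w_{ab}=\sum_{\alpha=1}^{k^2}H_\alpha(a,b)\,w_\alpha, \]
where $H_1,\dots,H_{k^2}$ is a basis of selfadjoint matrices for $M_k(\mathbb C)$, orthonormal for the unnormalized trace. Let $p_1,\dots,p_k$ be the spectral projections of $x$ for consecutive intervals of measure $1/k$, and let $c_a=p_avq$. Define
\[ z_j=\sum_{a,b}c_aw_{ab}c_b^*,\qquad z=\sum_{j\geq1}j^\beta2^{-j}z_j. \]
The exponent $\beta>0$ will be chosen in Part 4. Each $z_j$ is selfadjoint and has norm $k_j^{O(1)}$, so the series converges in norm in $W^*(X)$.

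\vspace{.07in}

\noindent Part 2: We estimate $d_t(z)$ for $t\leq1/2$. Let $p$ be a spectral projection of $x$ for an interval. Its coefficients in the Chebyshev basis $U_n(x)$ are $O(1/n)$, uniformly in the interval. The projection of $U_n(x)$ onto $W^*(x+\sqrt tS)$ is $(1+t)^{-n/2}U_n((x+\sqrt tS)/\sqrt{1+t})$. Hence
\[ d_t(p)^2\leq C\sum_{n\geq1}n^{-2}\min\{1,nt\}\leq C't|\log t|. \]
By (\ref{leib}), $d_t(z_j)\leq k_j^{O(1)}\min\{1,2^j\sqrt{t|\log t|}\}$. Summing over $j$ gives $d_t(z)^2=O(t|\log t|^c)$, with $c$ depending on $\beta$.

\vspace{.07in}

\noindent Part 3: Fix $t\leq1/2$. For $g\in\{x,u,y,v,z\}$ write $W_g=g+\sqrt tS_g$. Let $j$ be the least positive integer with $2^{-j}k_j^7\leq\sqrt t$. Then $j\geq2$, $j$ is comparable to $|\log t|$, and $2^j\leq2k_j^7t^{-1/2}$. Keep the notation of Part 1 for this $j$. We show that $z_j$ acts as noise in the last coordinate.

Apply Lemma \ref{fisher} in $qMq$, with a single block, to $\cA=W^*(h_j)$ and the variables $w_0=y_j,w_1,\dots,w_{k^2}$ and
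\[ Y_*=(t\theta_j)^{-1/2}qW_uq=2^{-j}t^{-1/2}s_j+\theta_j^{-1/2}qS_uq. \]
Give $\cW=\cA$ the norm $\|g\|_\infty+k^6\|g-\int g\|_2$. It is submultiplicative because $2\|g-\int g\|_2^2=\iint|g(\omega)-g(\omega')|^2$.

The operators $K$ with an index $*$ vanish. The operator $K_{\alpha\alpha'}$ kills the constants, and for $l\neq0$ it multiplies $h_j^l$ by
\[ (|\Lambda_\alpha||\Lambda_{\alpha'}|)^{-1/2}\,\#\{(n,n')\in\Lambda_\alpha\times\Lambda_{\alpha'}:n-n'=l\}. \]
These numbers are at most $k^{-12}$, and their squares sum to at most $1$. So $K_{\alpha\alpha'}$ has norm at most $k^{-12}$ on $L^2$ and at most $1$ from $L^2$ to $L^\infty$. Its norm on $\cW$ is therefore at most $2k^{-6}$. The only nonzero mean is that of $Y_*$, and its norm is at most $k^{-7}(2+k^6)$. As $k\geq200$, the lemma applies with $\epsilon=1/18$. It gives conjugate variables $\xi_\alpha$ for the $w_\alpha$, of norm at most $2$.

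Let $N_0$ be the von Neumann algebra generated by $x$, $v$, the $S_g$ with $g\neq u$, and the elements $s-qsq$, $y-qyq$, $S_u-qS_uq$. The corner $qN_0q$ is free from $\{qsq,qyq,qS_uq\}$. Indeed, over $W^*(x)$ these three elements are semicircular with covariance $g\mapsto\varphi(qg)q$, and their covariances with the other semicircular generators vanish. Put $Q=W^*(N_0,y_j,Y_*)$. By this freeness, $\xi_1,\dots,\xi_{k^2}$ remain the conjugate variables of $w_1,\dots,w_{k^2}$ relative to $qQq$. Testing on $qPq$ then shows that, in $M$, the vector $\theta_j\xi_\alpha$ represents the derivation that kills $Q$ and sends $w_{\alpha'}$ to $\delta_{\alpha\alpha'}\,q\otimes q$.

The element $vqv$ is free Poisson and is free from $W^*(x)$ \cite{ns}. So $c_ac_a^*$ is free Poisson in $p_aMp_a$, with rate $2$ and jump size $1/k$. In particular $c_ac_a^*\geq(\sqrt2-1)^2k^{-1}p_a$. Hence $r_a=c_a^*(c_ac_a^*)^{-1}\in Q$ satisfies $c_ar_a=p_a$ and $\|r_a\|\leq3\sqrt k$. As in (\ref{ab}), the vector
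\[ \theta_j\sum_{a,b,\alpha}\overline{H_\alpha(a,b)}\,r_b^*\xi_\alpha r_a \]
represents the derivation that kills $Q$ and sends $w_{ab}$ to $r_a\otimes r_b^*$. This derivation sends $z_j$ to $1\otimes1$. The algebra $Q$ contains $W_x,W_u,W_y,W_v,S_z$ and all $z_i$ with $i\neq j$. So $\zeta=J(W_z:Q)$ exists, and
\begin{equation}\label{zeta}
\|\zeta\|_2\leq j^{-\beta}2^jk_j^{O(1)}\leq j^{-\beta}k_j^{O(1)}t^{-1/2}.
\end{equation}

\vspace{.07in}

\noindent Part 4: We bound the remaining conjugate variables. Let $e=1-\sum_{i>\sqrt j}q_i$. Define derivations by
\[ \delta_yy=e\otimes e,\qquad\delta_vv=e\otimes e,\qquad\delta_us=e\otimes e+\sum_{i\leq\sqrt j}(2^i-1)\,q_i\otimes q_i, \]
where each one kills $W^*(x)$, the noise, and the other two of $s,y,v$. By (\ref{ab}), each is represented by a vector of norm at most $2^{\sqrt j}$.

The representing identity passes to limits in which the elements converge in norm and their derivatives converge in $M\hat\otimes M$. The function $f-1$ is $C^1$ with compact support, and $f''\in L^{3/2}$. So $f'$ has an integrable Fourier transform, by the Hausdorff--Young inequality. Duhamel's formula therefore extends the derivations to the $h_i$, and hence to the $z_i$.

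Let $g\in\{u,y,v\}$. Then $\delta_gW_g=e\otimes e$, and $\delta_g$ kills the other three of $W_x,W_u,W_y,W_v$. For $i>\sqrt j$ we have $eq_i=0$, so $\delta_gz_i=0$. For $i\leq\sqrt j$, the element $\delta_gz_i$ lies in $Q\hat\otimes Q$ and has norm $2^ik_i^{O(1)}$. Thus $\delta_gW_z$ has norm $j^{\beta/2}k_j^{O(1)}$ in $Q\hat\otimes Q$.

Subtract from $\delta_g$ the derivation that kills $Q$ and sends $W_z$ to $\delta_gW_z$. By (\ref{ab}) and (\ref{zeta}), that derivation is represented by a vector of norm $j^{-\beta/2}k_j^{O(1)}t^{-1/2}$. Then add the derivation that sends $W_g$ to $1\otimes1-e\otimes e$ and kills the other four coordinates. It is represented by $t^{-1/2}(S_g-eS_ge)$, and
\[ \|S_g-eS_ge\|_2^2=1-\varphi(e)^2\leq2\sum_{i>\sqrt j}\theta_i=O(j^{-4}). \]
The result is the free difference quotient with respect to $W_g$ on polynomials in the five coordinates. So the conjugate variable of $W_g$ has norm at most
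\[ 2^{\sqrt j}+j^{-\beta/2}k_j^{O(1)}t^{-1/2}+O(j^{-2}t^{-1/2}). \]
The exponents hidden in $k_j^{O(1)}$ do not depend on $\beta$. For large $\beta$, this bound and (\ref{zeta}) are both $O(t^{-1/2}|\log t|^{-2})$. Lemma \ref{last} now gives
\[ \Phi^*(W_x,W_u,W_y,W_v,W_z)=O(t^{-1}|\log t|^{-4/3}), \]
which is integrable near $0$.
\end{proof}

\end{document}
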